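# When is the decomposition rank finite?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a separable C\*-algebra has finite decomposition rank if and only if it has finite nuclear dimension, its irreducible representations are quasidiagonal, and its factorial traces, bounded or not, are quasidiagonal. Neither simplicity nor the UCT is assumed. If all quotients satisfy the UCT, the trace condition becomes the vanishing of a Breuer–Fredholm index, and it cannot be omitted. We compute the decomposition rank of all separable type I algebras and all separable nuclear $\mathcal Z$-stable algebras. We also exhibit a polycyclic group of exponential growth whose C\*-algebra has finite decomposition rank, which disproves a conjecture of Eckhardt and Wu.

## 1. Introduction

A C\*-algebra $A$ has *nuclear dimension* at most $n$ [WZ2] if its identity map is a point-norm limit of maps $\varphi\psi$. Here $\psi:A\to E_0\oplus\dots\oplus E_n$ is completely positive and contractive (c.p.c.), the $E_j$ are finite dimensional, and $\varphi$ is c.p.c. of order zero on each $E_j$. If $\varphi$ can also be chosen contractive, $A$ has *decomposition rank* at most $n$ [KW].

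### Previous results

Finite decomposition rank implies *strong quasidiagonality*, meaning that every irreducible representation is quasidiagonal [KW]. It also implies that all tracial states are quasidiagonal [BBSTWW]. The problem of what separates the two dimensions goes back to [WZ2, §9]. The best results I know of are these.

- For simple algebras, the difference is exactly quasidiagonality of the algebra and its traces [CETWW, CE]. For $\mathcal O_\infty$-stable algebras, it is quasidiagonality of all quotients [BGSW].
- Winter [Wi] proved $\operatorname{dr}A=\max_k\dim\operatorname{Prim}_kA$ for subhomogeneous $A$.
- One has $\operatorname{dr}(A\otimes\mathcal Z)\le2$ for locally subhomogeneous $A$ [TW, ENST]. For nuclear dimension, the recent preprint [OA] proves $\dim_{\rm nuc}(A\otimes\mathcal Z)\le1$ for all separable nuclear $A$.
- Finitely generated virtually nilpotent groups have C\*-algebras of finite decomposition rank [EGM]. Virtually polycyclic groups have C\*-algebras of finite nuclear dimension [EW].

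### New results

Write $\tilde A$ for the minimal unitization of $A$, and fix a free ultrafilter $\omega$.

**Definition.** A separable C\*-algebra $A$ is *factorially quasidiagonal* if the following holds for every factor representation $\pi$. Given a finite set $F\subset A$, $\varepsilon>0$ and a normal state $f$ of $\pi(A)''$, there is a finite-dimensional C\*-subalgebra $E\subset\pi(A)''$, with unit $p$, such that
$$f(p)>1-\varepsilon,\qquad \operatorname{dist}(\pi(a)p,E)<\varepsilon\quad(a\in F).$$

This is modelled on Popa's local approximation property [Po]. The norm condition survives cutting $E$ by a projection commuting with it. So for irreducible $\pi$ we may take $p$ of finite rank, and the condition says that $\pi$ is quasidiagonal.

Let $\pi$ be a type II factor representation, and let $\tau$ be the restriction of the trace of $\pi(A)''$ to $B=\pi(\tilde A)$. We call $\tau$ a *type II character* if it is finite on some nonzero positive element of $B$. In type II$_\infty$, such a trace is unbounded.

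A lower semicontinuous trace $\tau:B_+\to[0,\infty]$ on a separable unital nuclear algebra is *quasidiagonal* if $\tau=\tau_\omega\circ\psi$ for a unital $*$-homomorphism $\psi:B\to\prod_\omega E_m$. Here the $E_m$ are finite dimensional with positive traces $\tau_m$, not necessarily normalized, and
$$\tau_\omega(x)=\sup_{\varepsilon>0}\lim_\omega\tau_m((x_m-\varepsilon)_+)\qquad(x\ge0).$$
For tracial states this is the usual notion.

**Theorem A.** *For a separable C\*-algebra $A$, the following are equivalent.*

1. $\operatorname{dr}A<\infty$.
2. *$\dim_{\rm nuc}A<\infty$ and $A$ is factorially quasidiagonal.*
3. *$\dim_{\rm nuc}A<\infty$, $A$ is strongly quasidiagonal, and every type II character of $A$ is quasidiagonal.*

*In that case $\operatorname{dr}A\le2\dim_{\rm nuc}A+1$. If every quotient of $A$ satisfies the UCT, these conditions are also equivalent to:*

4. *$\dim_{\rm nuc}A<\infty$, $A$ is strongly quasidiagonal, and for every II$_\infty$ factor representation $\pi$, every Breuer–Fredholm matrix over $\pi(\tilde A)$ has index zero.*

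Let $d(A)$ be the supremum of the dimensions of the spectra of the continuous-trace ideals in quotients of $A$, with $\sup\emptyset=0$.

**Theorem B.** *Let $A$ be separable and factorially quasidiagonal. Suppose that every nonzero quotient of $A$ has a nonzero ideal which is type I or $\mathcal Z$-stable. Then $\operatorname{dr}A=\dim_{\rm nuc}A$. The common value is $0$ if $A$ is AF, and $\max(d(A),1)$ otherwise. Moreover, for separable $A$:*

1. *If $A$ is type I, then $\operatorname{dr}A=d(A)$ when $A$ is strongly quasidiagonal, and $\operatorname{dr}A=\infty$ otherwise.*
2. *If $A$ is nuclear and $\mathcal Z$-stable, then $\operatorname{dr}A\le1$ when all its quotients and type II characters are quasidiagonal, and $\operatorname{dr}A=\infty$ otherwise.*
3. *If $A$ is locally approximated by CCR algebras or by algebras of finite decomposition rank, then $\operatorname{dr}(A\otimes\mathcal Z)\le1$.*

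Part 1 contains Winter's theorem and covers all CCR algebras.

**Theorem C.**

1. *There is a polycyclic group $G=\mathbb Z^3\rtimes\mathbb Z^2$ of exponential growth with $\operatorname{dr}C^*(G)<\infty$.*
2. *There is a separable unital $\mathcal Z$-stable algebra of finite nuclear dimension and infinite decomposition rank which is strongly quasidiagonal, whose quotients satisfy the UCT, and whose tracial states are quasidiagonal.*

Part 1 answers the decomposition rank part of [EM, Question 5.3]. It disproves the conjecture in [EW] that, among finitely generated elementary amenable groups, finite decomposition rank characterizes virtual nilpotence. Part 2 shows that unbounded traces are needed in Theorem A.

I do not prove that a finite decomposition rank always equals the nuclear dimension. Outside the class in Theorem B, I obtain only the bound in Theorem A. No result of [OA] is used.

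### Conventions

Both dimensions are unchanged by unitization [KW, WZ2], as are the quasidiagonality conditions. We therefore take $A$ separable and unital unless stated otherwise. A *test set* is a finite set of self-adjoint contractions.

An order zero map has the form $\varphi=\varphi(1)\pi_\varphi$, where $\pi_\varphi$ is a $*$-homomorphism into the bidual commuting with $\varphi(1)$. We put $g(\varphi)=g(\varphi(1))\pi_\varphi$ [WZ1]. Cones over finite-dimensional algebras are projective [Lo]. Hence c.p.c. order zero maps on a finite-dimensional algebra lift from quotients, and almost order zero maps on it are close to order zero maps.

## 2. Weights

Let $B$ be a C\*-algebra with a given unital $*$-homomorphism $A\to B$, which we suppress from the notation. Call $h\in B$ an **$(F,\varepsilon)$-weight** if there are a finite-dimensional algebra $E$, a c.p.c. map $\psi:A\to E$ and a c.p.c. order zero map $\varphi:E\to B$ with
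$$h=\varphi(1),\qquad\|ah-\varphi\psi(a)\|\le\varepsilon\quad(a\in F).$$

Such an $h$ satisfies $\|[a,h]\|\le2\varepsilon$ on the test set $F$. Two further properties are immediate.

- If $g:[0,1]\to[0,1]$ is continuous and $g(s)\le Ks$, then $g(h)$ is an $(F,K\varepsilon)$-weight. In a von Neumann algebra $g$ may be Borel. In particular, $1_{[1/2,1]}(h)$ is an $(F,2\varepsilon)$-weight whose map $\varphi$ is a $*$-homomorphism.
- If $u$ is unitary and $\|[u,a]\|\le\delta$ on $F$, then $uhu^*$ is an $(F,\varepsilon+\delta)$-weight.

**Lemma 2.1.** *We have $\operatorname{dr}A\le n$ if and only if, for all $F$ and $\varepsilon$, there are $(F,\varepsilon)$-weights $h_0,\dots,h_n\in A$ with $\|1-\sum h_j\|\le\varepsilon$.*

*Proof.* Given weights, add their order zero maps and divide by $1+\varepsilon$.

Conversely, take a decomposition rank approximation which is accurate on $\{1\}\cup F\cup F^2$, where $F^2=\{a^2:a\in F\}$. We have
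$$\varphi(\psi(a))^2\le\varphi(\psi(a)^2)\le\varphi\psi(a^2),$$
so the first two terms are close. Stinespring's theorem then gives $\varphi\psi(a)\varphi(x)\approx\varphi(\psi(a)x)$, uniformly over contractions $x$. Take $x=1_{E_j}$. ∎

**Lemma 2.2.** *Let $q:B\to B/I$ be a quotient map, $\bar h\in B/I$ an $(F,\varepsilon)$-weight, and $\gamma>0$. There is an $(F,\varepsilon+\gamma)$-weight $h\in B$ with $\|q(h)-\bar h\|<\gamma$. If $\bar h\in q(J)$ for an ideal $J$, we can take $h\in J$.*

*Proof.* Lift the order zero map to an order zero map $\varphi$ into $J$. Let $e$ run through a quasicentral approximate unit of $I$. The maps $(1-e)^{1/2}\varphi(\cdot)(1-e)^{1/2}$ are asymptotically order zero. Their errors on $F$ have limit superior at most $\varepsilon$, because $\|(1-e)y\|\to\|q(y)\|$. Perturb one of them to an order zero map. ∎

**Lemma 2.3.** *Let $N$ be a von Neumann algebra with separable predual. Let $\pi_m,\pi:A\to N$ be unital $*$-homomorphisms with $\pi_m(A)''=N$ and $\pi_m\to\pi$ pointwise strong\*. Suppose that $p\in N$ is an $(F,\varepsilon)$-weight relative to $\pi$. Then there are $(F,2\varepsilon)$-weights $h_m\in A$ such that $\pi_m(h_m)$ converges strong\* to an element within $\varepsilon$ of $p$.*

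*Proof.* The bounded sequences $(b_m)$ in $A$ for which $\pi_m(b_m)$ converges strong\* form a C\*-algebra containing $A$. The limit map extends $\pi$, and it is onto $N$ by Kaplansky's theorem. Apply Lemma 2.2 and take coordinates. ∎

**Proposition 2.4.** *The following are equivalent.*

(a) *$A$ is factorially quasidiagonal.*

(b) *For every state $f$ and all $F,\varepsilon$, there is an $(F,\varepsilon)$-weight $h\in A$ with $f(h)>1-\varepsilon$.*

(c) *For all $F,\varepsilon$, some convex combination of $(F,\varepsilon)$-weights in $A$ is at least $1-\varepsilon$.*

*Proof.* (a)⇒(b). Using a conditional expectation onto $E$, the projection $p$ in the definition is an $(F,2\varepsilon)$-weight. Lemma 2.3 therefore gives (b) for factor states.

For a general state, take its central decomposition $f=\int f_x\,d\mu(x)$ into factor states. Choose a countable dense subset of the $(F,\varepsilon)$-weights. For almost every $x$, some member $h$ of this subset has $f_x(h)>1-\varepsilon$. Partitioning the measure space gives finitely many such weights $h_i$ and orthogonal central projections $z_i\in\pi_f(A)''$ with
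$$f\Big(\sum z_i\pi_f(h_i)\Big)>1-2\varepsilon.$$
This sum is an $(F,\varepsilon)$-weight. Apply Lemma 2.3 again.

(b)⇒(c). The convex hull of the elements $1-h$ consists of positive elements, and every state has infimum zero on it. By Hahn–Banach, it contains elements of arbitrarily small norm.

(c)⇒(b) is clear. For (b)⇒(a), use $1_{[1/2,1]}(\pi(h))$. ∎

Condition (c) strengthens the convex approximations of [BCW], and it implies nuclearity. It passes to tensor products, by tensoring weights. It passes to local approximation, by Arveson's extension theorem. Condition (a) clearly passes to ideals and quotients, and it holds for CCR algebras.

## 3. Merging weights

A sequence $(k_m)$ in $A$ is an *asymptotic weight* if $k_m$ is an $(F_m,\varepsilon_m)$-weight, where $\varepsilon_m\to0$ and the $F_m$ increase to a dense set of self-adjoint contractions.

The next lemma says that a weight and a much finer weight can share one colour. It is an analogue of absorbing small sets into large ones in the sum theorems of dimension theory.

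**Lemma 3.1.** *Let $h\in A$ be an $(F,\delta^2)$-weight and $(k_m)$ an asymptotic weight, all in an ideal $J$. Let $(c_m)$ be a central sequence of positive elements with $c_m+k_m\le1$. For $\omega$-almost all $m$, there is an $(F,3\delta)$-weight in $J$ within $3\delta$ of $c_mh+k_m$.*

*Proof.* Let $(E,\psi,\varphi)$ belong to $h$, and let $(E_m',\psi_m',\varphi_m')$ belong to $k_m$. On $E'=\prod_\omega E_m'$ we obtain maps with
$$a\varphi'(y)=\varphi'(\psi'(a)y),\qquad\varphi'(y)a=\varphi'(y\psi'(a))\qquad(a\in A,\ y\in E').$$
Thus $\psi'$ is a $*$-homomorphism modulo the ideal $\ker\varphi'$. Lift $\psi'\varphi$, taken modulo this ideal, to order zero maps $\chi_m:E\to E_m'$. Put
$$Q_m=1_{[\delta,1]}(\chi_m(1)),\qquad g(s)=\min(1,s/\delta).$$
Then $\varphi'(Q)$ commutes with $C^*(\varphi(E))$, and
$$g(h)\varphi'(Q)=\varphi'(Q),\qquad(h-\delta)_+\varphi'(1-Q)=0.$$

In $A_\omega$, set
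$$u=c(h-\delta)_++\varphi'(Q),\qquad v=\varphi'(1-Q).$$
These are orthogonal positive contractions, and $u+v$ is within $\delta$ of $ch+k$. The map $\Phi(x)=g(\varphi)(x)u$ is order zero, $\Phi(1)=u$, and $\|au-\Phi\psi(a)\|\le\delta$ on $F$.

Modulo $\ker\varphi'$, the element $\psi'(a)Q=\psi'(ag(h))Q$ is within $\delta$ of $g(\chi)(\psi(a))Q\in QE'Q$. Hence
$$\|av-\varphi'((1-Q)\psi'(a)(1-Q))\|\le\delta\qquad(a\in F).$$

It remains to lift. Let $v_m=\varphi_m'(1-Q_m)$ and $e_m=(1-v_m/\delta)_+$. Since $\Phi(E)$ is orthogonal to $v$, the map $\Phi$ lifts to order zero maps $\Phi_m:E\to\overline{e_mJe_m}$. These are orthogonal to $(v_m-\delta)_+$. The required weight is $\Phi_m(1)+(v_m-\delta)_+$, with finite-dimensional algebra $E\oplus(1-Q_m)E_m'(1-Q_m)$. ∎

**Proof of Theorem A, 1⇒2.** Let $\operatorname{dr}A\le n$, and let $f$ be a state. Put
$$\beta=\sup_{F,\varepsilon}\ \inf\{f(1-h):h\text{ is an }(F,\varepsilon)\text{-weight}\}.$$
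Choose an asymptotic weight with $\limsup f(1-k_m)\le\beta$, and put $c=1-k$. Take $(F,\delta^2)$-weights $h_0,\dots,h_n$ as in Lemma 2.1. Then
$$\sum_j\big(1-(ch_j+k)\big)=c\sum_j(1-h_j)\le(n+\delta^2)c.$$
Lemma 3.1, applied to the best $j$, gives an $(F,3\delta)$-weight $h$ with
$$f(1-h)\le\frac{n+\delta^2}{n+1}\beta+4\delta.$$
As $F$ and $\delta$ are arbitrary, $\beta\le n\beta/(n+1)$. So $\beta=0$, which is Proposition 2.4(b). ∎

## 4. A rotation lemma

The following is a form of Berg's technique of gradual interchange. Fix an integer $L\ge2$. For $1\le i<L$, let $\theta_i$ equal $0$ on $[0,i/L]$, equal $\pi/2$ on $[(i+1)/L,1]$, and be linear in between.

**Lemma 4.1.** *There is $\gamma(L)>0$ with the following property. Let $0\le x'\le x\le1$ be commuting elements of a unital C\*-algebra, and put $b_i=\theta_i(x)-\theta_i(x')$. Suppose that $\|V_i\|\le2$ and*
$$xV_i=x'V_i=\tfrac iLV_i,\qquad\|(V_i^*V_i-1)b_i\|\le\gamma(L)\qquad(1\le i<L).$$
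*Let $U=R_{L-1}\cdots R_1$, where $R_i=\exp(V_ib_i-b_iV_i^*)$. Then $\|Ux'U^*-x\|\le4/L$.*

*Proof.* By passing to an ultraproduct of counterexamples, it suffices to prove the bound $3/L$ when $V_i^*V_ib_i=b_i$.

In the joint spectrum $X$ of $x,x'$, put $O_0=\{x\ne x'\}$ and $O_i=\{b_i\ne0\}$. Let $\mathcal C\subset C(X,M_L)$ consist of the matrices whose $(i,j)$ entry lies in $C_0(O_i\cap O_j)$, for $0\le i,j<L$. The $V_i$ have orthogonal ranges, which are annihilated by $C_0(O_0)$. So, with $V_0=1$, the formula
$$\Lambda(ge_{ij})=V_i\,g(x,x')V_j^*$$
defines a $*$-homomorphism on $\mathcal C$.

Put $D=\operatorname{diag}(x,\frac1L,\dots,\frac{L-1}L)$, and define $D'$ likewise from $x'$. Let $R$ be the ordered product of the rotations through the angles $b_i$ in the coordinate planes $(0,i)$. Then
$$xU-Ux'=\Lambda(DR-RD'),$$
so we may estimate at a point of $X$.

If all $b_i$ vanish there, then $R=1$ and $x-x'\le1/L$. Otherwise, let $l$ and $u$ be the first and last indices with $b_i\ne0$. Then
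$$|x'-l/L|\le1/L,\qquad|x-u/L|\le1/L,\qquad b_i=\pi/2\quad(l<i<u).$$
Change the zeroth entry of $D'$ to $l/L$. The $l$-th rotation now fixes the matrix. Each rotation with $l<i<u$ exchanges the diagonal entries $0$ and $i$. The result is within $1/L$ of $\operatorname{diag}(\frac uL,\frac1L,\dots,\frac{L-1}L)$. That matrix is fixed by the $u$-th rotation and is within $1/L$ of $D$. The total error is at most $3/L$. ∎

## 5. From nuclear dimension to decomposition rank

In a nuclear dimension approximation, the spectral projections of $\psi(1)$ need not almost commute with the image of $A$. We split $\psi(1)$ approximately into two summands for which they do.

Let $\mathcal M=\prod_\omega M_{r_m}$, let $\Theta:A\to\mathcal M$ be c.p.c. of order zero, and put $t=\Theta(1)$. Fix $F$ and $L$, and set
$$\eta=\frac1{2L},\qquad\sigma(a)=\max(t,\eta)^{-1/2}\,\Theta(a)\,\max(t,\eta)^{-1/2}.$$
Then $\sigma$ is c.p.c. of order zero and commutes with $t$. Also $\sigma(1)=\min(1,t/\eta)$ and $\|\Theta(a)-\sigma(a)t\|\le\eta\|a\|$.

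A *$\kappa$-step element* is a sum $\sum_{i=1}^L\frac iLp_i$, where the $p_i$ are orthogonal projections with $\|[p_i,\sigma(a)]\|\le\kappa$ for $a\in F$.

**Proposition 5.1.** *If $A$ is factorially quasidiagonal, then for every $\kappa>0$ there are $\kappa$-step elements $w,w'$ with $\|t-w-w'\|\le6/L$.*

*Proof.* Fix a small $\delta>0$. We write $o(1)$ for bounds which depend only on $L,\delta$ and tend to zero with $\delta$. Ranks of projections in $\mathcal M$ are totally ordered along $\omega$. Write $n\ll e$ if $\lim_\omega\operatorname{rank}n_m/\operatorname{rank}e_m=0$.

*Step 1: weights give matrix units commuting with $t$.* We use Lin's theorem [Li]: two commuting self-adjoint elements of $\mathcal M$ have commuting self-adjoint lifts. It was used for a related purpose in [BW].

Let $h$ be an $(F,\delta)$-weight with data $(E,\psi,\varphi)$. For each simple summand $\alpha$ of $E$, with matrix units $\epsilon^\alpha_{kl}$, put
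$$d_\alpha=\sigma\varphi(\epsilon^\alpha_{11}),\qquad v^\alpha_k=g(\sigma\varphi)(\epsilon^\alpha_{k1}),\qquad g(s)=\min(2s,1).$$
Choose commuting positive contractive lifts $t_m,d_m$ of $t,d_\alpha$. For an interval $S\subset[\eta,1]$, define
$$e_\alpha(S)=\big(1_S(t_m)1_{[1/2,1]}(d_m)\big)_m,\qquad e_\alpha=e_\alpha([\eta,1]).$$
Then $\iota(\epsilon^\alpha_{kl})=v_k^\alpha e_\alpha v_l^{\alpha*}$ defines a $*$-homomorphism $\iota:E\to\mathcal M$ commuting with $t$.

For $y\in e_\alpha\mathcal Me_\alpha$, put $\hat y=\sum_kv_k^\alpha yv_k^{\alpha*}$. The map $y\mapsto\hat y$ is a $*$-homomorphism commuting with $\iota(E)$. Let $P(S)=\sum_\alpha\widehat{e_\alpha(S)}$ and $P=\iota(1)$.

On $P$ we have $\sigma(1)=1$, $\sigma(h)\ge1/2$ and $\sigma\varphi(x)P=\iota(x)\sigma(h)$. Consequently,
$$\|\sigma(a)P-\iota\psi(a)\|\le2\delta\qquad(a\in F).\tag{1}$$
Every subprojection of $P$ commuting with $\iota(E)$ therefore commutes with $\sigma(F)$ up to $2\delta$.

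The elements $t,\sigma(h),P$ commute, and $(t-\eta)_+(\sigma(h)-\frac12)_+(1-P)=0$. So, for continuous $b\ge0$ vanishing on $[0,\eta]$,
$$b(t)(1-P)\le2b(t)(1-\sigma(h)).\tag{2}$$

*Step 2: cutting outside a small remainder.* By Proposition 2.4(c), choose a convex combination $\sum\lambda_\nu h_\nu\ge1-\delta$ of $(F,\delta)$-weights. Apply Step 1 to each $h_\nu$, obtaining $E_\nu,\psi_\nu,\iota_\nu,P_\nu$.

Let $j=(\alpha,i)$ range over the finitely many pairs for which $\alpha$ is a summand of some $E_\nu$, $1\le i<L$, and
$$e_j:=e_\alpha([i/L,1])\ne0.$$
Write $i=i(j)$. Choose $c_j\ge i/L$ in the support of the distribution of $t$ under the normalized limit trace of $e_j\mathcal Me_j$. Partition $[\eta,1]$ into at most $2L$ intervals $S_l$ of length at most $1/L$, so that each $c_j$ lies in the closure of only one.

Let $\operatorname{tr}_j$ be the normalized limit trace of $\hat e_j\mathcal M\hat e_j$. Apply Proposition 2.4(b) to the average of the states $a\mapsto\operatorname{tr}_j(\hat e_j\sigma(a)\hat e_j)$, and apply Step 1 to the resulting weight. This gives orthogonal projections $\Pi_l=P(S_l)$ such that:

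- $\Pi_l$ commutes with $t$, and $t$ has spectrum in $\overline{S_l}$ on $\Pi_l$;
- $\|[\Pi_l,\sigma(a)]\|\le2\delta$ for $a\in F$.

Put $r=1-\sum\Pi_l$. By (2), the numbers $\operatorname{tr}_j(\hat e_jr\hat e_j)$ can be made arbitrarily small. By a diagonal argument (Kirchberg's $\varepsilon$-test), we may assume that they are all zero.

The positive element $\sum_ke_jv_k^{\alpha*}rv_k^\alpha e_j$ then has normalized trace zero. Taking spectral projections of a lift, at thresholds tending slowly to zero, gives projections $n_j\le e_j$ with
$$n_j\ll e_j,\qquad r\hat e_j=r\hat n_j.\tag{3}$$

*Step 3: room for copies of the remainder.* We choose projections $n_j'\le e_j-n_j$, equivalent to $n_j$, such that the projections $q_j=\widehat{n_j'}$ satisfy
$$tq_j=c_jq_j,\qquad q_jq_{j'}=q_j\sigma(a)q_{j'}=q_j\sigma(a)^2q_{j'}=0\quad(j\ne j',\ a\in F).\tag{4}$$

Choose them in order of increasing rank of $e_j$. At stage $j$, the orthogonality conditions exclude a subspace of $e_j$ whose dimension is at most a constant times $\sum_{j'\le j}\operatorname{rank}n_{j'}$. This is $\ll e_j$. Every neighbourhood of $c_j$ has a spectral subspace occupying a positive proportion of $e_j$. Hence there is room for $n_j'$ in that spectral subspace, even when the neighbourhood shrinks slowly along $\omega$. This proves (4).

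By (3), $rq_j=0$. Hence $q_j\le\Pi_l$ for a single $l$. By (1) and (4), any sum of distinct $q_j$'s commutes with $\sigma(F)$ up to $2\delta$.

Let $u_j$ be a partial isometry from $n_j$ to $n_j'$. Define
$$W_{\nu,i}=\sum_{\alpha\text{ in }E_\nu}\hat u_{(\alpha,i)},\qquad X_i=\sum_\nu\lambda_\nu^{1/2}W_{\nu,i},\qquad V_i=X_ir.$$
Since $W_{\nu,i}$ commutes with $\iota_\nu(E_\nu)$,
$$[\sigma(a),X_i]=\sum_\nu\lambda_\nu^{1/2}\big(\sigma(a)-\iota_\nu\psi_\nu(a)\big)W_{\nu,i}-\sum_\nu\lambda_\nu^{1/2}W_{\nu,i}\big(\sigma(a)-\iota_\nu\psi_\nu(a)\big).$$
By (4), the terms within each sum have orthogonal ranges. By (1), the commutator therefore has norm at most $4\delta$. Thus $V_i$ is a contraction commuting with $\sigma(F)$ up to $o(1)$.

By (3), $V_i^*V_i=\sum_\nu\lambda_\nu rP_\nu([i/L,1])r$. It follows from (2) that
$$\|(V_i^*V_i-1)\theta_i(t)r\|\le\pi\delta.\tag{5}$$

*Step 4: rotation.* Set
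$$z=\sum_j\Big(c_j-\frac{i(j)}L\Big)q_j,\qquad x=t-z,\qquad x'=x-tr.$$
Explicitly,
$$x'=\sum_j\frac{i(j)}Lq_j+\sum_lt\Big(\Pi_l-\sum_{q_j\le\Pi_l}q_j\Big).$$
Rounding shows that each of $z$ and $x'$ is within $1/L$ of an $o(1)$-step element.

We have $xV_i=x'V_i=\frac iLV_i$ and $\theta_i(x)-\theta_i(x')=\theta_i(t)r$. By (5), Lemma 4.1 gives a unitary $U$ with $\|Ux'U^*-x\|\le4/L$. Its formula shows that $U$ commutes with $\sigma(F)$ up to $o(1)$. Since $t=x+z$, the proposition follows for small $\delta$. ∎

**Proof of Theorem A, 2⇒1 and the bound.** Let $\dim_{\rm nuc}A=n$. By [WZ2, Proposition 3.2], there are $(n+1)$-coloured approximations $(E,\psi,\varphi)$ whose maps $\psi$ are asymptotically order zero. Fix $F$ and $L$. Define $t=\psi(1)$ and the c.p.c. map $\sigma:A\to E$ by the formula above.

In every matrix block of every sufficiently late approximation, $t$ is within $7/L$ of a sum of two $L^{-2}$-step elements, and $\|\psi(a)-\sigma(a)t\|\le1/L$ on $F$. Otherwise, an ultraproduct of offending blocks would contradict Proposition 5.1, since orthogonal projections lift.

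Assemble the blocks of colour $j$ into step elements $w_j,w_j'\in E_j$. For $w_j=\sum\frac iLp_i$, use the maps
$$A\longrightarrow\bigoplus_ip_iE_jp_i\longrightarrow A,\qquad a\mapsto(p_i\sigma(a)p_i)_i,\qquad(y_i)\mapsto\varphi\Big(\sum_i\tfrac iLy_i\Big).$$
The first is c.p.c. and the second is c.p.c. of order zero. Their composition sends $a\in F$ to within $1/L$ of $\varphi(\sigma(a)w_j)$. Do the same for $w_j'$.

These $2n+2$ colours reproduce $\varphi\psi$ on $F$ up to $10(n+1)/L$. The total return map sends the unit to within $7(n+1)/L$ of $\varphi\psi(1)\approx1$. A small rescaling makes it contractive. Hence $\operatorname{dr}A\le2n+1$. ∎

## 6. Exact values

The next argument follows the strategy in [TW] of covering most of the unit and then filling the holes. The use of semicircular elements to produce isometries comes from [HT, Oz].

**Proposition 6.1.** *Let $A$ be factorially quasidiagonal. For every test set $F\subset A$ and $\varepsilon>0$, there are $(F,\varepsilon)$-weights $g_0,g_1\in A\otimes\mathcal Z$ with $\|g_0+g_1-1\|\le\varepsilon$.*

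*Proof.* Let $l_1,l_2$ be the creation operators on full Fock space. Put $s_k=l_k+l_k^*$ and $C=C^*(1,s_1,s_2)$. By [Oz, Theorem 4.1], $C$ embeds in $\mathcal Z_\omega$. The embedding is unital because $\mathcal Z_\omega$ has no nontrivial projections. As $A$ is nuclear, we obtain a $*$-homomorphism $A\otimes C\to(A\otimes\mathcal Z)_\omega$ fixing $A$. By Lemma 2.2, it suffices to find the weights in $A\otimes C$.

Identify $C_1=C^*(1,s_1)$ with $C[0,1]$ so that the vacuum state is Lebesgue measure. Let $\mathbb E:A\otimes C_1\to A$ be integration. Then
$$l_2^*yl_2=\mathbb E(y)\qquad(y\in A\otimes C_1).$$

Fix $L$ and a positive contraction $x\in C_1$ which, for each $1\le i<L$, equals $i/L$ on an interval. Choose $c_i\ge0$ supported in that interval with $\int c_i^2=1$. The element $1-x$ has the same form. It is therefore enough to find $(F,\varepsilon)$-weights within $4/L$ of $x$ for arbitrarily small $\varepsilon$.

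Take a convex combination $\sum\lambda_\nu h_\nu\ge1-\delta$ of $(F,\delta)$-weights. Choose disjointly supported positive contractions $\beta_\nu\in C_1$ with $\int\beta_\nu\ge(1-\delta)\lambda_\nu$. Then $h=\sum h_\nu\otimes\beta_\nu$ is an $(F,\delta)$-weight, and $\mathbb E(1-h)\le2\delta$. Put
$$x'=x\min(2h,1),\qquad y=\min(1,2-2h),\qquad a_i=c_i(1-y),\qquad V_i=a_is_2y.$$
The element $x'$ is an $(F,2\delta)$-weight, and $xV_i=x'V_i=\frac iLV_i$. Also,
$$\|l_2^*y\|^2=\|\mathbb E(y^2)\|\le4\delta,\qquad\|1-\mathbb E(a_i^2)\|\le8\delta\|c_i\|^2.$$
As $\delta\to0$, it follows that $V_i=a_il_2y+o(1)$ and $V_i^*V_i=y^2+o(1)$.

Since $y=1$ wherever $x\ne x'$, Lemma 4.1 applies. Its unitary $U$ commutes with $F$ up to $o(1)$. So $Ux'U^*$ is an $(F,o(1))$-weight within $4/L$ of $x$. ∎

Call an ideal $I\subset A$ *$n$-coverable in $A$* if, for all $F,\varepsilon$ and every finite $S\subset I$, there are $(F,\varepsilon)$-weights $k_0,\dots,k_n\in I$ with
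$$\sum k_j\le1,\qquad\Big\|\Big(1-\sum k_j\Big)b\Big\|\le\varepsilon\quad(b\in S).$$
By rescaling, it is enough to obtain the first inequality approximately.

**Lemma 6.2.** *Let $A$ be factorially quasidiagonal, with ideals $I\subset J$.*

(a) *If $I$ is $\mathcal Z$-stable, it is $1$-coverable in $A$.*

(b) *If $I$ has continuous trace and spectrum $Y$ with $\dim Y\le n$, it is $n$-coverable in $A$.*

(c) *If $I$ is $n$-coverable in $A$ and $J/I$ is $n$-coverable in $A/I$, then $J$ is $n$-coverable in $A$.*

*Proof.* (a) As $I\cong I\otimes\mathcal Z^{\otimes\infty}$, there are unital $*$-homomorphisms $\rho_m:\mathcal Z\to M(I)$ asymptotically commuting with $I$. It follows that $b[a,\rho_m(z)]\to0$ for $b\in I$ and $a\in A$.

Take a quasicentral approximate unit $e=(e_m)$ of $I$. After passing to a subsequence of $(\rho_m)$, the element $e\in I_\omega$ commutes with $A$ and $\rho(\mathcal Z)$ and annihilates their commutators. So $\Theta(a\otimes z)=ea\rho(z)$ defines a c.p.c. order zero $A$-module map $A\otimes\mathcal Z\to I_\omega$. The weights $\Theta(g_0),\Theta(g_1)$ sum approximately to $e$. Lift them by Lemma 2.2.

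(b) Each $y\in Y$ gives an irreducible representation $\pi_y$ of $A$ which maps $I$ onto the compact operators. By quasidiagonality, there is a finite-rank projection $P$ which almost commutes with $\pi_y(F)$ and almost acts as a unit on $\pi_y(S)$.

Lift $PB(H_y)P$ to an order zero map $\varphi_y$ into $I$. Put $h_y=\varphi_y(1)$ and $\psi_y=P\pi_y(\cdot)P$. The norm functions of elements of $I$ are continuous on $Y$. Hence, for $z$ in a neighbourhood $U_y$ of $y$,
$$\|\pi_z(ah_y-\varphi_y\psi_y(a))\|<\varepsilon,\qquad\|\pi_z((1-h_y)b)\|<\varepsilon\qquad(a\in F,\ b\in S).$$

The set $K$ where some $b\in S$ has norm at least $\varepsilon$ is compact. Choose finitely many functions $f_\lambda\in C_c(Y)_+$ supported in sets $U_{y(\lambda)}$, with sum at most $1$ and equal to $1$ on $K$. Since $\dim Y\le n$, we can arrange that they form $n+1$ families, each with disjoint supports. Let $k_j$ be the sum of the $f_\lambda h_{y(\lambda)}$ over the $j$-th family.

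(c) Lift sufficiently good weights for $J/I$ to $(F,\delta^2)$-weights $h_0,\dots,h_n\in J$. Choose asymptotic weights $k_0,\dots,k_n$ in $I$ such that $c=1-\sum k_j$ has positive coordinates and annihilates $I$ in $A_\omega$. Lemma 3.1 gives $(F,3\delta)$-weights in $J$ close to the coordinates of $ch_j+k_j$. They have the required properties, because
$$1-\sum_j(ch_j+k_j)=c\Big(1-\sum_jh_j\Big)$$
and $a\mapsto ca$ is a c.p.c. map factoring through $A/I$. ∎

**Proof of Theorem B.** Here $A$ need not be unital. By [WZ2], $d(A)\le\dim_{\rm nuc}A\le\operatorname{dr}A$, and either dimension is zero exactly when $A$ is AF.

Suppose $d(A)<\infty$. Put $n=d(A)$ if $A$ is type I, and $n=\max(d(A),1)$ otherwise. Coverability passes to closures of increasing unions. So there is a maximal ideal $I\subset A$ among those which are $n$-coverable in $\tilde A$.

Every nonzero type I algebra has a nonzero continuous-trace ideal. Thus Lemma 6.2 forces $I=A$. Part (c) then shows that $\tilde A$ is $n$-coverable, and Lemma 2.1 gives $\operatorname{dr}A\le n$. This proves the main assertion.

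For type I algebras, factorial and strong quasidiagonality coincide, which gives part 1. For $\mathcal Z$-stable algebras, no irreducible image contains a nonzero compact operator. By Voiculescu's theorem, strong quasidiagonality is then equivalent to quasidiagonality of all quotients. Part 2 follows from Theorem 7.2 below. Part 3 follows from Section 3 and the permanence properties after Proposition 2.4, since $\operatorname{dr}\mathcal Z=1$. ∎

## 7. Characters

**Lemma 7.1.** *Let $B$ be a separable unital nuclear subalgebra of a von Neumann algebra $N$ with normal semifinite trace $\tau$. Let $E_m\subset N$ be finite-dimensional algebras whose units $p_m$ have finite trace. If $p_m\to1$ strongly and $\operatorname{dist}(bp_m,E_m)\to0$ for all $b\in B$, then $\tau|_B$ is quasidiagonal.*

*Proof.* The compressions $p_mbp_m$ define a unital $*$-homomorphism into $\prod_\omega E_m$. For $b\ge0$, we have $\tau((p_mbp_m-\varepsilon)_+)\le\tau(b)$. By lower semicontinuity, the limit inferior of these numbers is at least $\tau((b-\varepsilon)_+)$. ∎

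**Theorem 7.2.** *A separable nuclear C\*-algebra is factorially quasidiagonal if and only if it is strongly quasidiagonal and all its type II characters are quasidiagonal.*

This proves 2⇔3 in Theorem A.

*Proof.* Suppose that $A$ is factorially quasidiagonal. We have already noted strong quasidiagonality. In a type II factor representation, apply the definition with a faithful normal state. Cut the resulting algebras by large finite projections in their commutants, and use Lemma 7.1.

For the converse, let $B=\pi(\tilde A)\subset M=B''$, with $M$ a factor. Fix a test set $F\subset B$ and a normal state $f$. Type I factors are covered by strong quasidiagonality, so assume that $M$ is not type I. Let $K(M)$ be the closed ideal generated by the finite projections. Put $J=B\cap K(M)$ and $S=\{1\}\cup F\cup F^2$. The symbol $\approx$ denotes a norm error which can be made arbitrarily small.

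We use two standard facts.

- **Intertwining.** Suppose that $\sigma$ is a c.p.c. map, almost multiplicative on $S$, and $X^*aX\approx\sigma(a)$ on $S$. Then $aX\approx X\sigma(a)$ on $F$, as one sees by expanding $|aX-X\sigma(a)|^2$.
- **Excision** [AAP]. For a pure state $g$ of $B$ and finitely many $b\in B$, there is a nonzero projection $p\in M$ with $pbp\approx g(b)p$. Take $p=1_{[1/2,1]}(d)$, where $d$ is an excising positive contraction with $g(d)=1$. If $g(J)=0$, then $p$ is infinite.

*Case 1: $J=0$.* Here $M$ is properly infinite. The algebra $B$ is separable and prime, so it has a faithful irreducible representation $\rho$. Its image contains no nonzero compact operator, since otherwise $M$ would be type I.

By Glimm's lemma [BO, §1.7], unital completely positive (u.c.p.) maps from $B$ to matrix algebras are limits of compressions of $\rho$. Nuclearity and quasidiagonality of $\rho$ therefore give an almost multiplicative compression $\psi:B\to M_k$ of $\rho$ and a u.c.p. map $\beta:M_k\to B$ with $\beta\psi\approx\mathrm{id}$ on $S$. Put $\Psi=\psi\otimes1_M$.

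By proper infiniteness, $\beta(x)=V^*(x\otimes1)V$ for an isometric column $V$ over $M$. On the other hand, Kadison transitivity gives $\psi(a)=(g(b_i^*ab_j))_{ij}$ for a pure state $g$ and elements $b_i\in B$. Take an excising projection $p=vv^*$, with $v\in M$ an isometry. The row $W=(b_1v,\dots,b_kv)$ satisfies $W^*aW\approx\Psi(a)$ on $S$.

Let $\iota$ be the inclusion of $B$ in $M$. Write $\sim$ for unitary equivalence over $M$ up to a small error on $F$. Intertwining gives $\iota\sim\Psi\oplus\Lambda$ and $\Psi\sim\iota\oplus\Lambda'$ for some maps $\Lambda,\Lambda'$. Since $\Psi$ is equivalent to its infinite repeat,
$$\iota\sim\Psi\oplus\Psi\oplus\Lambda\sim\Psi\oplus\iota,\qquad\Psi\sim(\iota\oplus\Lambda')^{\oplus\infty}\sim\iota\oplus\Psi.$$
So $\iota\sim\Psi$. Thus $F$ is close to a unital matrix subalgebra of $M$, as required.

*Case 2: $J\ne0$.* The trace $\tau$ of $M$ now restricts to a character. We first construct a large weight in $M\bar\otimes\mathcal R$, where $\mathcal R$ is the hyperfinite II$_1$ factor. The construction adapts the excision argument of Matui and Sato [MS].

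The identity map of a unital nuclear algebra is a point-norm limit of finite sums of maps
$$a\longmapsto\sum_{i,j}g(b_i^*ab_j)c_i^*c_j,\qquad g\text{ a pure state}.\tag{6}$$
Indeed, by Krein–Milman and Kadison transitivity, completely positive maps into $M_k$ are approximated by sums of maps $a\mapsto(g(b_i^*ab_j))_{ij}$. Completely positive maps out of $M_k$ are sums of maps $e_{ij}\mapsto c_i^*c_j$.

Choose such an approximation $T_1$ for $B$ on $S$. Choose one for $B/J$, and lift its coefficients to obtain $T_2:B\to B$. The pure states occurring in $T_2$ vanish on $J$.

The ideal $J$ is weakly dense in $M$. It has a quasicentral approximate unit whose members have finite support projections. Choose such a member $e$ which almost commutes with $S$ and satisfies
$$f(e^2)\approx1,\qquad(1-e^2)^{1/2}(a-T_2(a))\approx0\quad(a\in S).$$
If $M$ is finite, take $e=1$ and $T_2=0$.

Quasidiagonality of $\tau$ gives algebras $(E_m,\tau_m)$. Map them into $M$ preserving traces, after normalizing $\tau_m$ if $M$ is finite. We obtain a $*$-homomorphism $\sigma:B\to M_\omega$ with $\tau_\omega\sigma=\tau$. Here $M_\omega$ is the norm ultrapower. By the Choi–Effros theorem, $\sigma$ lifts to c.p.c. maps through the $E_m$.

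Let $\mathcal N_0\subset M_\omega$ be the ideal of sequences whose support projections have trace tending to zero, and let $\mathcal N$ be its closure. Put $D=\overline{eBe}$. We can arrange that
$$\sigma(d)-d\in\mathcal N\qquad(d\in D).\tag{7}$$

To see this, note that the spectral projections of a lift of $\sigma(e)$ above any fixed positive threshold have limit trace at most $\tau(\operatorname{supp}e)$. Let the threshold tend slowly to zero. After a unitary conjugation, both $D$ and $\sigma(D)$ lie in $(qMq)_\omega$ for a finite projection $q\in M$. By Connes' theorem [Co], two $*$-homomorphisms from a separable nuclear algebra into a tracial ultrapower of a II$_1$ factor are unitarily equivalent if they induce the same trace. Lifting this unitary and conjugating again gives (7).

Choose $n\in\mathcal N_0$ sufficiently far along a quasicentral approximate unit of $\mathcal N$. Put
$$y_0=(1-n)^{1/2}\sigma(e),\qquad y_1=n^{1/2}\sigma(e),\qquad y_2=\sigma((1-e^2)^{1/2}).$$
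By (7), $\sigma(e)a\sigma(e)-\sigma(eae)\in\mathcal N$, so $y_0^*ay_0\approx y_0^*\sigma(a)y_0$. Therefore
$$\sigma(a)\approx y_0^*ay_0+y_1^*\sigma(T_1(a))y_1+y_2^*\sigma(T_2(a))y_2\qquad(a\in S).\tag{8}$$

Index the summands (6) of $T_1$ and $T_2$ by $\nu$, and let $y^\nu$ be $y_1$ or $y_2$ accordingly. Choose orthogonal nonzero projections $r_0,r_\nu\in\mathcal R$ with $\operatorname{tr}(r_0)\approx1$. Choose excising projections $p_\nu\in M$ for the states $g_\nu$.

There is a partial isometry $w_\nu\in(M\bar\otimes\mathcal R)_\omega$ with range under $p_\nu\otimes r_\nu$ whose initial projection fixes every $\sigma(c_{\nu i})y^\nu\otimes r_0$. For $T_1$, this is because these elements have supports of trace tending to zero. For $T_2$, it is because their supports are finite and $p_\nu$ is infinite. Define
$$X=y_0\otimes r_0+\sum_{\nu,i}(b_{\nu i}\otimes1)\,w_\nu\,(\sigma(c_{\nu i})y^\nu\otimes r_0).$$
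The orthogonality of the $r$'s removes cross terms. So (8) gives
$$X^*(a\otimes1)X\approx\sigma(a)\otimes r_0\qquad(a\in S).$$

Hence $X$ is close to a partial isometry with initial projection $\sigma(1)\otimes r_0$, which almost intertwines $\sigma\otimes r_0$ with the inclusion of $B\otimes1$. Lift it to partial isometries, and use them to transport the algebras $E_m\otimes r_0$. Their range projections are $(F,\varepsilon)$-weights in $M\bar\otimes\mathcal R$, with $\varepsilon$ as small as desired.

These weights are large. The projection $1\otimes r_0$ centralizes $f\otimes\operatorname{tr}$, and $y_0y_0^*-e^2\in\mathcal N$. Thus
$$\lim_\omega(f\otimes\operatorname{tr})(XX^*)\ge\lim_\omega(f\otimes\operatorname{tr})(y_0y_0^*\otimes r_0)=f(e^2)\operatorname{tr}(r_0)\approx1.$$

Finally, $M\cong M\bar\otimes\mathcal R^{\bar\otimes\infty}$ by [Co]. Moving the $m$-th tensor factor outside gives isomorphisms $\vartheta_m:M\to M\bar\otimes\mathcal R$ with
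$$\vartheta_m(x)\to x\otimes1\ \text{ strong*},\qquad\|(f\otimes\operatorname{tr})\vartheta_m-f\|\to0.$$
Lemma 2.3 now gives an $(F,2\varepsilon)$-weight $h\in B$ with $f(h)\approx1$. The weight $1_{[1/2,1]}(h)\in M$ provides the required finite-dimensional algebra. ∎

## 8. The index criterion

Let $\tau$ be a faithful lower semicontinuous trace on a separable unital nuclear algebra $B$. Let $J$ be the closed ideal generated by the positive elements of finite trace, and suppose $J\ne0$. Define
$$\operatorname{ind}_\tau=\tau_*\circ\partial:K_1(B/J)\longrightarrow K_0(J)\longrightarrow\mathbb R.$$
For a II$_\infty$ character, $J=B\cap K(M)$ and this is the Breuer index. The next argument follows the treatment of quasidiagonal extensions in [BD], while keeping track of the trace.

**Proposition 8.1.** *If $\tau$ is quasidiagonal, then $\operatorname{ind}_\tau=0$. The converse holds if $B/J$ is quasidiagonal and both $J$ and $B/J$ satisfy the UCT.*

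*Proof.* Suppose $\tau=\tau_\omega\psi$. Then $\psi$ maps $J$ into the corresponding ideal for $\tau_\omega$. The index map of that ideal vanishes, because $\prod_\omega E_m$ has stable rank one. Naturality gives $\operatorname{ind}_\tau=0$.

For the converse, if $J=B$, use the theorem that faithful tracial states on separable nuclear UCT algebras are quasidiagonal [TWW]. Assume $J\ne B$.

Let $\mathcal Q$ be the universal UHF algebra. Choose positive contractions $d_l$ which generate $J$ and whose supports have finite trace. Choose orthogonal nonzero projections $q_l\in\mathcal Q$ with sufficiently small traces. Then $\sum2^{-l}d_l\otimes q_l$ generates a full hereditary subalgebra $D\subset J\otimes\mathcal Q$ on which the trace is bounded and faithful.

By [Sc, Theorem A], a separable nuclear UCT algebra with a faithful tracial state embeds, preserving the trace, in a simple unital AF algebra with unique trace. Embed that AF algebra further in the one whose ordered $K_0$-group is the rational span of its trace values.

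Brown's stable isomorphism $J\otimes\mathcal Q\otimes\mathbb K\cong D\otimes\mathbb K$ preserves traces. Passing to the hereditary subalgebra generated by the image of $J$, we obtain a nondegenerate trace-preserving embedding $J\to C_0$. Here $C_0$ is simple AF, and its trace identifies $K_0(C_0)$ with a divisible subgroup of $\mathbb R$.

Put $C=\mathbb K\otimes C_0$. The embedding extends to a $*$-homomorphism $\rho$ from $B$ into a corner of $M(C)$, which defines an extension of $B/J$ by $C$. By the UCT,
$$\operatorname{Ext}(B/J,C)=\operatorname{Hom}(K_1(B/J),K_0(C)).$$
The class of our extension is $\operatorname{ind}_\tau=0$.

Let $s_0$ be a faithful representation of $B/J$ with no nonzero compact operators in its image and with infinite-dimensional null space. By Kasparov's theorem, $s_0\otimes1$ is an absorbing trivial extension [Bl, §15.12]. Hence there are a $*$-homomorphism $s:B/J\to M(C)$ and a unitary conjugate $\Pi$ of $\rho\oplus s\oplus(s_0\otimes1)$ with
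$$\Pi(b)-s_0(b)\otimes1\in C\qquad(b\in B).$$

The map $\Pi$ preserves the trace. This is clear on $J_+$. On $B_+\setminus J$ both traces are infinite, because of the summand $s_0\otimes1$.

By Voiculescu's theorem, $s_0$ is quasidiagonal. So $C$ has an approximate unit of projections $p_m$ which is quasicentral for $\Pi(B)$. Each $p_mCp_m$ is AF. Lemma 7.1, applied in the trace representation of $C$, finishes the proof. ∎

**Proof of Theorem A, 3⇔4.** If all quotients of $A$ satisfy the UCT, so do all their ideals. Quotients of a strongly quasidiagonal algebra are quasidiagonal. Thus Proposition 8.1 applies to every type II character. In a II$_\infty$ factor representation with $B\cap K(M)=0$, every Breuer–Fredholm matrix over $B$ is invertible, so the index condition is automatic. ∎

## 9. Proof of Theorem C

### A polycyclic group

Identify $\mathbb Z^3$ with the ring of integers of a totally real cubic field. Let $\Gamma\cong\mathbb Z^2$ be a torsion-free subgroup of finite index in its unit group. Put
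$$G=\mathbb Z^3\rtimes\Gamma,\qquad A=C^*(G)=C(\mathbb T^3)\rtimes\Gamma.$$
Every $\gamma\ne1$ in $\Gamma$ acts hyperbolically, so $G$ has exponential growth. By [EW], $\dim_{\rm nuc}A<\infty$. We verify condition 4 of Theorem A.

Berend's theorem [Be] says that every proper closed $\Gamma$-invariant subset of $\mathbb T^3$ is finite. The action is topologically free, so every nonzero ideal of $A$ meets $C(\mathbb T^3)$ nontrivially [AS]. Hence every proper quotient of $A$ is subhomogeneous, and all quotients satisfy the UCT.

Finite orbits are dense, so $A$ is residually finite dimensional. In particular, it is quasidiagonal, and its faithful irreducible representations contain no nonzero compact operators. Thus $A$ is strongly quasidiagonal. For groups of this form, that observation is due to Eckhardt [Ec].

Let $\tau$ be a II$_\infty$ character. Its representation is faithful, so we regard $A\subset M$. Put $J=A\cap K(M)$. Then $J\cap C(\mathbb T^3)=C_0(U)$, where $Y=\mathbb T^3\setminus U$ is finite.

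For a Borel set $S\subset\mathbb T^3$, let $1_S\in M$ be its spectral projection. Then $\mu(S)=\tau(1_S)$ is an invariant measure, finite on compact subsets of $U$.

**The measure $\mu$ has no atoms.** The projection of a finite orbit is central, and it cannot be $1$ in a faithful representation. An infinite orbit is dense, so it has infinitely many points in some compact subset of $U$. These points have equal mass, which must be zero.

**We have $J=C_0(U)\rtimes\Gamma$.** Each $\gamma\ne1$ has only finitely many fixed points. Partitioning into sets disjoint from their $\gamma$-translates shows that $\tau(1_Su_\gamma)=0$ whenever $\mu(S)<\infty$. Let $\mathbb E:A\to C(\mathbb T^3)$ be the canonical expectation. By normality,
$$\tau(x^*x)=\int\mathbb E(x^*x)\,d\mu\qquad(x\in A).$$
If this is finite, then $\mathbb E(x^*x)\in C_0(U)$, so $x\in C_0(U)\rtimes\Gamma$.

**The index vanishes.** The group $K_1(A/J)=K_1(C(Y)\rtimes\Gamma)$ is generated by the unitaries $1_{\{y\}}u_\gamma+1-1_{\{y\}}$, where $y\in Y$ and $\gamma\ne1$ fixes $y$. Let $V$ be a small neighbourhood of $y$. Modulo $K(M)$, this unitary is represented by the partial isometry $1_Vu_\gamma1_V+1-1_V$. Its index is
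$$\mu(V\setminus\gamma^{-1}V)-\mu(V\setminus\gamma V),\tag{9}$$
and both terms are finite.

Follow each $\gamma$-orbit from an entry into $V$ to the next exit. This gives a measure-preserving bijection between the two sets in (9), apart from two exceptional sets: entries which never leave, and exits whose whole past lies in $V$.

Each exceptional set $W$ is wandering. So for compact $K\subset U$,
$$\sum_{n\in\mathbb Z}\mu(W\cap\gamma^{-n}K)=\sum_{n\in\mathbb Z}\mu(\gamma^nW\cap K)\le\mu(K)<\infty.$$
Hence almost every point of $W$ approaches $Y$ in both time directions. Such points lie in $(Y+E^s)\cap(Y+E^u)$, where $E^s,E^u$ are the images in $\mathbb T^3$ of the stable and unstable subspaces of $\gamma$. That intersection is countable. As $\mu$ has no atoms, $\mu(W)=0$, and (9) vanishes.

Theorem A gives $\operatorname{dr}C^*(G)<\infty$.

### An obstruction invisible to bounded traces

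Let $D$ be the simple unital AF algebra with $K_0(D)=\mathbb Q^2$, the strict order, and unit class $(3,3)$. Choose a projection $e\in D$ of class $(2,1)$. The two extremal traces $t_1,t_2$ take the values $2/3$ and $1/3$ on $e$.

With $S$ the unilateral shift, put
$$v=S\otimes e+S^*\otimes(1-e),\qquad J=\mathbb K\otimes D,\qquad B=C^*(1,v,J).$$
Then $J$ is a simple essential ideal, and $B/J\cong C(\mathbb T)$. So $B$ has finite nuclear dimension [WZ2], and all its quotients satisfy the UCT.

The traces $\tau_i=\operatorname{Tr}\otimes t_i$ are faithful II$_\infty$ characters of $B$. They are infinite on $B_+\setminus J$, because slicing such an element by $t_i$ gives a noncompact operator. The indices of $v$ for $\tau_1$ and $\tau_2$ are $-1/3$ and $1/3$.

The trace $\tau_1+\tau_2$ therefore has index zero. It is quasidiagonal by Proposition 8.1. Since it is faithful, $B$ is quasidiagonal. All proper quotients of $B$ are commutative.

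Now let $A=B\otimes\mathcal Z$. It has finite nuclear dimension. All its quotients are quasidiagonal and satisfy the UCT, so it is strongly quasidiagonal. Its tracial states vanish on the stable ideal $J\otimes\mathcal Z$. They factor through $C(\mathbb T)\otimes\mathcal Z$ and are therefore quasidiagonal.

However, $v\otimes1$ has nonzero index for the character $\tau_1\otimes\tau_{\mathcal Z}$. By Theorem A, $\operatorname{dr}A=\infty$. ∎
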